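\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Subelliptic estimates without convexity]{Subelliptic estimates from Gromov hyperbolicity without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
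We show that a bounded pseudoconvex domain with Lipschitz boundary satisfies a subelliptic estimate whenever its complete K\"ahler-Einstein metric is Gromov hyperbolic. This was previously known for convex and for $\Cb$-convex domains. In particular, for smoothly bounded pseudoconvex domains, hyperbolicity of this metric implies finite type. The Lipschitz assumption cannot be relaxed to H\"older continuity of every order less than one. We also identify the Gromov boundary with the Euclidean boundary. Finally, without assuming hyperbolicity, we show that the growth of the metric determines the orders of subelliptic estimates below $1/2$, up to the endpoint.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\Cb^n$ be a bounded pseudoconvex domain. Write $\norm{\cdot}_s$ for the norm of the $L^2$-Sobolev space $W^s(\Omega)$, defined by restriction from $\Cb^n$ and applied to forms coefficientwise. One says that $\Omega$ satisfies a \emph{subelliptic estimate of order $\epsilon>0$} when, for some constant $C$,
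\[
\norm{u}_\epsilon\le C\big(\norm{\dbar u}_0+\norm{\dbar^*u}_0\big)
\]
for every $1\le q\le n$ and every $(0,q)$-form $u\in\dom(\dbar)\cap\dom(\dbar^*)$.

When $\partial\Omega$ is smooth, Catlin~\cite{Ca83,Ca87} proved that such an estimate exists exactly when $\partial\Omega$ has finite D'Angelo type. For rough boundaries, Zimmer~\cite{Z22} proposed using the interior geometry instead. Let $g_\Omega$ be the complete K\"ahler-Einstein metric of Cheng-Yau~\cite{CY80} and Mok-Yau~\cite{MY}, and let $d_\Omega$ be its distance. Zimmer showed that a bounded \emph{convex} domain satisfies a subelliptic estimate if $(\Omega,d_\Omega)$ is Gromov hyperbolic~\cite[Theorem 1.1]{Z22}. Recently Sarkar~\cite{Sa} extended this to \emph{$\Cb$-convex} domains with Lipschitz boundary. Our main result removes the convexity assumption altogether.

\begin{theorem}\label{thm:main}
Suppose $\Omega\subset\Cb^n$ is a bounded pseudoconvex domain with Lipschitz boundary. If $(\Omega,d_\Omega)$ is Gromov hyperbolic, then $\Omega$ satisfies a subelliptic estimate.
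\end{theorem}

\begin{remark} \
\begin{enumerate}
\item Bounded convex domains have Lipschitz boundary. Sarkar works with the Kobayashi metric, which on a bounded $\Cb$-convex domain is bi-Lipschitz to $g_\Omega$ by~\cite{NA,Ye}. So Theorem~\ref{thm:main} contains both results mentioned above.
\item No bound on the sectional curvature or the injectivity radius of $g_\Omega$ is assumed.
\item The converse already fails for convex domains, see~\cite{Z22}.
\end{enumerate}
\end{remark}

Together with Catlin's necessary condition~\cite{Ca83}, Theorem~\ref{thm:main} gives the following.

\begin{corollary}\label{cor:type}
Suppose $\Omega\subset\Cb^n$ is a bounded pseudoconvex domain with $C^\infty$ boundary. If $(\Omega,d_\Omega)$ is Gromov hyperbolic, then $\partial\Omega$ has finite D'Angelo type.
\end{corollary}

This was known for convex~\cite{Z16} and $\Cb$-convex~\cite{Sa} domains. For the Kobayashi metric, it is asked in~\cite{ADF} whether hyperbolicity even excludes analytic disks from a smooth boundary. Our arguments use the Einstein equation, so they answer that question only when the two metrics are comparable.

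Theorem~\ref{thm:main} follows from the next two results. The first turns hyperbolicity into a pointwise estimate. Let $\delta_\Omega$ denote the Euclidean distance to $\partial\Omega$.

\begin{theorem}[see Section~\ref{sec:growth}]\label{thm:growth}
Under the hypotheses of Theorem~\ref{thm:main}, there exist $c,\epsilon>0$ such that $g_\Omega\ge c\,\delta_\Omega^{-2\epsilon}g_{\rm Euc}$.
\end{theorem}

The second says that this growth is necessary and sufficient for subellipticity, with the same exponent.

\begin{theorem}[see Section~\ref{sec:order}]\label{thm:order}
Suppose $\Omega\subset\Cb^n$ is a bounded pseudoconvex domain with Lipschitz boundary and $0<\epsilon_0\le1/2$. If one of the following statements holds for all $\epsilon\in(0,\epsilon_0)$, then so do the others. Here $c>0$ may depend on $\epsilon$.
\begin{enumerate}
\item $\Omega$ satisfies a subelliptic estimate of order $\epsilon$.
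\item $g_\Omega\ge c\,\delta_\Omega^{-2\epsilon}g_{\rm Euc}$.
\item The Bergman metric of $\Omega$ is at least $c\,\delta_\Omega^{-2\epsilon}g_{\rm Euc}$.
\item Every boundary point has a neighborhood $V$ such that $V\cap\Omega$ carries a bounded continuous function $G$ with $i\partial\dbar G\ge c\,\delta_\Omega^{-2\epsilon}\,i\partial\dbar\norm{z}^2$ as currents.
\end{enumerate}
\end{theorem}

The implication $(4)\Rightarrow(1)$ is due to Catlin and Straube. Other earlier work is discussed in Section~\ref{sec:order}. We make no claim at the endpoint $\epsilon=\epsilon_0$.

The proof also extends Zimmer's theorem on intersections~\cite[Theorem 1.3]{Z22}.

\begin{corollary}[see Section~\ref{sec:final}]\label{cor:intersection}
Suppose $\Omega_1,\dots,\Omega_m$ satisfy the hypotheses of Theorem~\ref{thm:main}. If $\bigcap_j\Omega_j$ is a domain with Lipschitz boundary, then it satisfies a subelliptic estimate.
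\end{corollary}

Sarkar~\cite{Sa} observed that Theorem~\ref{thm:growth} can fail for $\Cb$-convex domains when no boundary regularity is assumed. We show that the Lipschitz hypothesis in Theorem~\ref{thm:main} is sharp on the H\"older scale.

\begin{example}[see Section~\ref{sec:example}]\label{ex:holder}
For every $n\ge2$ there is a bounded domain $\Omega\subset\Cb^n$ such that
\begin{enumerate}
\item $\Omega$ is biholomorphic to the ball, so $(\Omega,d_\Omega)$ is Gromov hyperbolic,
\item $\partial\Omega$ is locally a graph of class $C^{0,\alpha}$ for every $\alpha<1$, and
\item $\Omega$ satisfies no subelliptic estimate.
\end{enumerate}
\end{example}

Theorem~\ref{thm:growth} also determines the Gromov compactification.

\begin{theorem}[see Section~\ref{sec:compactification}]\label{thm:compactification}
Under the hypotheses of Theorem~\ref{thm:main}, the identity map of $\Omega$ extends to a homeomorphism from $\overline\Omega$ onto the Gromov compactification of $(\Omega,d_\Omega)$. On $\partial\Omega$ it is bi-H\"older for the Euclidean and visual metrics.
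\end{theorem}

The homeomorphism was known for convex domains~\cite{BGZ} and for Lipschitz $\Cb$-convex domains~\cite{BGNT}. For the H\"older estimates in those cases see~\cite{Sa}. Since biholomorphisms are isometries, we obtain the following. It applies, for example, when $\Omega_1$ is the ball.

\begin{corollary}
Suppose $f:\Omega_1\to\Omega_2$ is a biholomorphism between bounded pseudoconvex domains with Lipschitz boundaries and $(\Omega_1,d_{\Omega_1})$ is Gromov hyperbolic. Then $f$ extends to a homeomorphism $\overline\Omega_1\to\overline\Omega_2$ which is bi-H\"older on $\partial\Omega_1$.
\end{corollary}

\subsection{Outline of the paper}
\begin{enumerate}
\item Section~\ref{sec:background} collects standard estimates.
\item Sections~\ref{sec:outline} through~\ref{sec:compactification} prove Theorems~\ref{thm:growth} and~\ref{thm:compactification}. The argument is outlined in Section~\ref{sec:outline}.
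\item Sections~\ref{sec:order} and~\ref{sec:final} prove Theorems~\ref{thm:order} and~\ref{thm:main}.
\item Section~\ref{sec:example} constructs Example~\ref{ex:holder}.
\end{enumerate}

\part{Preliminaries}

\section{Background material}\label{sec:background}

\subsection{Notation}
Let $\Omega\subset\Cb^n$ be a bounded pseudoconvex domain.
\begin{enumerate}
\item The Euclidean norm is $\norm{\cdot}$ and open Euclidean balls are written $\Bb(x;r)$. We put $\delta=\delta_\Omega$ and $\Lambda=1+\max\{0,\log(1/\delta)\}$.
\item We normalize $g=g_\Omega$ so that
\[
g_{j\bar k}=\frac{\partial^2\phi}{\partial z_j\partial\bar z_k},\qquad\text{where }\phi=\phi_\Omega:=\log\det(g_{j\bar k}).
\]
We set $\abs{v}_g^2=\sum g_{j\bar k}v_j\bar v_k$. The closed $d_\Omega$-ball of radius $r$ about $x$ is $B(x,r)$. Volumes $\vol$ and averages $\avg$ are taken with respect to $g$.
\item The operator $\Delta=\sum g^{j\bar k}\partial_j\partial_{\bar k}$ is a quarter of the Laplace-Beltrami operator. Thus $\Delta\phi=n$, and $\Delta u\ge0$ when $u$ is plurisubharmonic.
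\item We fix $o\in\Omega$ and put $h(x)=d_\Omega(o,x)$. The Gromov product is $(x|y)_o=\frac12(h(x)+h(y)-d_\Omega(x,y))$.
\item The letters $c,C$ denote positive constants which may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.
\end{enumerate}

\subsection{Consequences of the Ricci bound}

The following facts hold because $g$ is complete and its Ricci curvature is bounded below. See~\cite{CY75,SC,Li}.

\begin{theorem}\label{thm:ricci} \
\begin{enumerate}
\item \emph{(Volume comparison)} For $0<r\le R$ we have $\vol B(x,R)\le C(n,r,R)\vol B(x,r)$.
\item \emph{(Gradient estimate)} If $u>0$ and $\Delta u=u$ on $\Omega$, then $\abs{\nabla u}_g\le C(n)u$.
\item \emph{(Mean value inequality)} If $q>0$ and $u\ge0$ is smooth with $\Delta u\ge-Au$ on $B(x,1)$, then $u(x)^q\le C(n,A,q)\avg_{B(x,1)}u^q$.
\item \emph{(Weak Harnack inequality)} For $r>0$ there are $p,C>0$, depending only on $n$ and $r$, with the following property. If $A\ge0$ and $u\ge0$ is bounded with $\Delta u\le A$ weakly on $B(x,2r)$, then
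\[
\big(\avg_{B(x,r)}u^p\big)^{1/p}\le C\big(A+\operatorname{ess\,inf}_{B(x,r)}u\big).
\]
\end{enumerate}
\end{theorem}

Part (2) is the local Cheng-Yau estimate for the positive harmonic function $u(x)\cos2t$ on $\Omega\times(-\pi/4,\pi/4)$. Part (4) is the usual inequality for $v=u+A$, which satisfies $\Delta v\le v$.

The next lemma is a local version of a well-known estimate for holomorphic sections, see~\cite{Ti,DS}.

\begin{lemma}\label{lem:section}
Suppose $f$ is holomorphic on $\Omega$, $0\le\mu\le1$, and $W=\abs{f}e^{-\mu\phi}$. Then the local Lipschitz constant of $W$ at $x$, with respect to $d_\Omega$, is at most $C(n)\sup_{B(x,2)}W$.
\end{lemma}

\begin{proof}
View $f$ as a section $s$ of the trivial line bundle with metric $e^{-2\mu\phi}$, whose curvature is $2\mu g$. Then $W=\abs{s}$, and the Bochner formulas give
\begin{equation}\label{eq:bochner}
\Delta\abs{s}^2=\abs{\nabla s}^2-2n\mu\abs{s}^2,\qquad
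\Delta\abs{\nabla s}^2\ge-(2n+5)\abs{\nabla s}^2.
\end{equation}
Integrating the first formula against the square of a Lipschitz cutoff function gives $\int_{B(x,1)}\abs{\nabla s}^2\le C\int_{B(x,2)}\abs{s}^2$. By the second formula, the mean value inequality, and volume comparison, $\abs{\nabla s}(x)\le C\sup_{B(x,2)}\abs{s}$.
\end{proof}

Take $\mu=0$ and $f(z)=z_j-x_j$. For a tangent vector $v$ at $x$ this gives
\begin{equation}\label{eq:cauchy}
\norm{v}\le C\abs{v}_g\sup_{y\in B(x,2)}\norm{y-x}.
\end{equation}
In particular $g\ge c\,g_{\rm Euc}$ and $\norm{x-y}\le Cd_\Omega(x,y)$.

We also need a local form of the Schwarz lemma for volume forms~\cite{Ya,MY}.

\begin{lemma}\label{lem:schwarz}
Suppose $\Omega'$ is another bounded pseudoconvex domain and $F$ is a complex affine automorphism of $\Cb^n$ with $F(B(x,R))\subset\Omega'$. Let
\[
u=\phi_{\Omega'}\circ F+\log\abs{\det F'}^2-\phi_\Omega.
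\]
Then $u(x)\le C(n,R)$. If $R\ge1$, then $u(x)\le Ce^{-cR}$, where $c,C$ depend only on $n$. In particular, $u\le0$ if $F(\Omega)\subset\Omega'$.
\end{lemma}

\begin{proof}
By the arithmetic-geometric mean inequality,
\[
\Delta u=\operatorname{tr}_g(F^*g_{\Omega'})-n\ge n(e^{u/n}-1)\ge u.
\]
Let $\varrho=d_\Omega(x,\cdot)$. Laplacian comparison gives $\Delta\varrho\le C(1+1/\varrho)$ in the barrier sense, which suffices for the maximum principle.

For the first claim we may assume $R\le1$. The function $w=R^2-\varrho^2$ satisfies $\Delta\log w\ge-Cw^{-2}$. So $w^2e^{u/n}\le C$ at a maximum point of $u+2n\log w$, and hence also at $x$.

Now let $R\ge1$. By the first claim $u\le C$ on $B(x,R-1)$. For small $c=c(n)$ we have $\Delta\cosh(c\varrho)\le\cosh(c\varrho)$. Hence $u-C\cosh(c\varrho)/\cosh(c(R-1))$ has no positive maximum on $B(x,R-1)$. Evaluate at $x$.
\end{proof}

Comparing $\Omega$ with a ball containing it and with $\Bb(x;\delta(x))$ gives
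\begin{equation}\label{eq:phi}
-C\le\phi\le2n\log(1/\delta)+C.
\end{equation}

\subsection{Lipschitz domains}

\emph{From here through Section~\ref{sec:final}, $\partial\Omega$ is Lipschitz.} That is, near each $\xi\in\partial\Omega$ there are real orthonormal coordinates $(x',x_{2n})$ centered at $\xi$ in which $\Omega$ is the region above the graph of an $L$-Lipschitz function of $x'$, for some $L\ge1$. We use two consequences.
\begin{enumerate}
\item[(L1)] There are a neighborhood $V$ of $\xi$, a unit vector $\nu$, and $t_0>0$ such that $z+t\nu\in\Omega$ and $\delta(z+t\nu)\asymp\delta(z)+t$ for $z\in V\cap\Omega$ and $0\le t\le t_0$.
\item[(L2)] There is a convex open neighborhood $U$ of $\xi$ such that $\Omega\cap U$ is star-shaped with respect to every point of some ball.
\end{enumerate}
For (L2), take $U=\{\norm{x'}<s,\ \abs{x_{2n}}<4Ls\}$ with $s$ small, and any ball in $U\cap\{x_{2n}>3Ls\}$.

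\begin{theorem}[Harrington~\cite{Ha}]\label{thm:harrington}
There are $\eta>0$ and a plurisubharmonic function $\rho$ on $\Omega$ with $-\rho\asymp\delta^\eta$.
\end{theorem}

Zimmer~\cite{Z20} used such functions to prove $h\ge c\log(1/\delta)-C$. We need a version of his estimate with a moving base point.

\begin{lemma}\label{lem:depth}
For $r\in(0,1]$ there are $c,C>0$ with the following property. If $\delta\ge t$ on at least half of $B(x,r)$, by volume, then $\delta(y)\ge c\,t\,e^{-Cd_\Omega(x,y)}$ for all $y\in\Omega$.
\end{lemma}

\begin{proof}
Volume comparison and the weak Harnack inequality for $-\rho$ give $\delta\ge ct$ on $B(x,2)$. So the hypothesis holds at every point of $B(x,1)$ with $ct$ in place of $t$. Iterate along a geodesic from $x$ to $y$.
\end{proof}

\subsection{Visual metrics}

Recall that $(\Omega,d_\Omega)$ is \emph{Gromov hyperbolic} if there is a constant $C$ such that $(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-C$ for all $x,y,z$. In that case there are $\lambda>0$ and a continuous symmetric function $d_o:\Omega\times\Omega\to(0,\infty)$ such that
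\begin{equation}\label{eq:visual}
d_o(x,z)\le d_o(x,y)+d_o(y,z)\quad\text{and}\quad d_o(x,y)\asymp e^{-\lambda(x|y)_o}.
\end{equation}
See~\cite[Section 3.6.2]{DSU} or~\cite[Section 11]{Z22}. Note that $d_o$ does not vanish on the diagonal.

\part{Growth of the K\"ahler-Einstein metric}

\section{Prior work and outline of the proof of Theorem~\ref{thm:growth}}\label{sec:outline}

On a convex or $\Cb$-convex domain, the invariant metrics are comparable to the reciprocal of the distance to the boundary along complex lines. Theorem~\ref{thm:growth} then becomes a statement about affine disks, and it is proved in that form in~\cite{Z22,Sa}. On a general pseudoconvex domain there is no such description. We work instead with the potential $\phi$.

\begin{enumerate}
\item In Section~\ref{sec:star} we observe that on a star-shaped domain the radial derivatives of the potential yield positive solutions of $\Delta P=P$. The gradient estimate for these solutions bounds the metric from above.
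\item In Section~\ref{sec:descent} we deduce that near a Lipschitz boundary, $\phi$ can always be lowered by a definite amount with a step of bounded $d_\Omega$-length and of Euclidean length $O(\delta)$. This does not use hyperbolicity.
\item In Section~\ref{sec:growth} we compare $\norm{x-y}$ with a small power of $d_o(x,y)$ by a maximum principle on $\Omega\times\Omega$. Doubling the variables is a familiar way to prove H\"older estimates, see~\cite{IL}. Here the weak Harnack inequality excludes a maximum near the diagonal, and the step from (2) controls a maximum far from it.
\end{enumerate}

\section{Star-shaped domains}\label{sec:star}

\begin{lemma}\label{lem:star}
Suppose $D\subset\Cb^n$ is a bounded pseudoconvex domain which is star-shaped with respect to every point of $\Bb(a;2r)$. Put $\psi=\phi_D$,
\[
P_b(z)=2n+d\psi_z(z-b),
\]
and $P=P_a$. Then:
\begin{enumerate}
\item $P>0$, and $P/2\le P_b\le2P$ for $b\in\Bb(a;r)$,
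\item the Euclidean gradient of $\sigma:=1/P$ is bounded on $D$,
\item $\sigma\le C\delta_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $g$, $\nabla$, and $\Delta$ refer to $D$. For $b\in\Bb(a;2r)$ and $s\ge0$, the map $z\mapsto b+e^{-s}(z-b)$ sends $D$ into itself. The function
\[
\psi_s(z)=\psi\big(b+e^{-s}(z-b)\big)-2ns
\]
solves $\log\det(\partial_j\partial_{\bar k}\psi_s)=\psi_s$, and $\psi_s\le\psi$ by Lemma~\ref{lem:schwarz}. Its derivative at $s=0$ is $-P_b$. Hence
\[
P_b\ge0\quad\text{and}\quad\Delta P_b=P_b.
\]
Since $P_{a\pm v}=P\mp d\psi(v)$, we get $\abs{d\psi(v)}\le P\norm{v}/(2r)$ for all $v$. If $P(z)=0$, then $d\psi_z=0$ and so $P(z)=2n$, which is absurd. This proves (1).

By (1) and the gradient estimate, $\abs{\nabla P_b}_g\le CP$ for $b\in\Bb(a;r)$. So for each fixed $v\in\Cb^n$, the function $z\mapsto d\psi_z(v)$ has gradient of $g$-length at most $CP\norm{v}$. The same is then true of
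\[
\sum_jv_j\frac{\partial\psi}{\partial z_j}=\frac12\big(d\psi(v)-i\,d\psi(iv)\big).
\]
Applying $\dbar$ to this function gives the form $\sum g_{j\bar k}v_j\,d\bar z_k$, whose length is a fixed multiple of $\abs{v}_g$. Therefore $\abs{v}_g\le CP\norm{v}$, and
\[
\abs{dP(v)}\le\abs{\nabla P}_g\abs{v}_g\le CP^2\norm{v}.
\]
This is (2).

By completeness, the segment from $z\in D$ to a nearest boundary point has infinite $g$-length. Since $\abs{v}_g\le CP\norm{v}$, the infimum of $\sigma$ on this segment is zero. So (3) follows from (2).
\end{proof}

\section{Lowering the potential}\label{sec:descent}

In this section we prove the following.

\begin{proposition}\label{prop:descent}
There are a compact set $K\subset\Omega$ and $C_0>0$ such that for every $x\in\Omega\setminus K$ there exists $x'\in\Omega$ with
\[
d_\Omega(x,x')\le C_0,\qquad\norm{x-x'}\le C_0\delta(x),\qquad\phi(x')\le\phi(x)-1.
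\]
\end{proposition}

We first record a consequence. Put $\phi_0=\phi-\inf\phi$.

\begin{corollary}\label{cor:heights}
On $\Omega$ we have $\Lambda\asymp1+h\asymp1+\phi_0$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:depth} with $x=o$ gives $\Lambda\le C(1+h)$. Starting from $x$ and iterating Proposition~\ref{prop:descent}, we reach $K$ in at most $\phi_0(x)$ steps. So $h\le C(1+\phi_0)$. Finally, $\phi_0\le C\Lambda$ by~\eqref{eq:phi}.
\end{proof}

For the rest of the section fix $\xi\in\partial\Omega$. Let $U$ be as in (L2) and put $D=\Omega\cap U$, which is pseudoconvex. Let $a,r,\psi,P,\sigma$ be as in Lemma~\ref{lem:star}, so that $\sigma\le C\delta_D\le C\delta$. The symbols $g$, $\Delta$, and $B(x,R)$ again refer to $\Omega$.

Choose neighborhoods $V_1\Subset V_0\Subset U$ of $\xi$ such that $\sigma\le1/(16n)$ on $V_1\cap\Omega$. Since $\norm{x-y}\le Cd_\Omega(x,y)$, there is $r_0\in(0,1]$ such that
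\[
B(x,r_0)\subset U\ \text{ for }x\in V_0\cap\Omega,\qquad B(x,2r_0)\subset V_0\ \text{ for }x\in V_1\cap\Omega.
\]
Lemma~\ref{lem:schwarz}, applied to the identity map in both directions, gives a constant $A_0$ with
\begin{equation}\label{eq:localization}
\phi\le\psi\le\phi+A_0\quad\text{on }V_0\cap\Omega.
\end{equation}
We will not need to compare the metrics $g_D$ and $g_\Omega$ themselves.

\begin{lemma}\label{lem:sigma}
For $x\in V_1\cap\Omega$ and $y\in\Omega$ we have $\delta(y)\ge c\,\sigma(x)e^{-Cd_\Omega(x,y)}$.
\end{lemma}

\begin{proof}
Let $T_t(z)=a+e^{-t}(z-a)$ and $s=c_0\sigma(x)$, where $c_0>0$ is a small constant. For $z\in D$ put
\[
I(z)=\psi(z)-\psi(T_sz)+2ns=\int_0^s\frac{dt}{\sigma(T_tz)}.
\]
By Lemma~\ref{lem:star}, $\abs{\sigma(T_tz)-\sigma(z)}\le Ct$. Hence $I(x)\le1$ if $c_0$ is small enough, and
\begin{equation}\label{eq:I}
I(z)\ge\int_0^s\frac{dt}{C(\delta(z)+t)}=\frac1C\log\Big(1+\frac{s}{\delta(z)}\Big).
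\end{equation}

Now consider $u=\phi+A_0-\psi\circ T_s+2ns$ on $B(x,2r_0)$. By~\eqref{eq:localization} we have $0\le I\le u\le I+A_0$. Since $\psi\circ T_s$ is plurisubharmonic, $\Delta u\le n$. As $u(x)\le1+A_0$, the weak Harnack inequality shows that $u\le C$ on at least half of $B(x,r_0)$. On that set $\delta\ge cs$ by~\eqref{eq:I}. Now apply Lemma~\ref{lem:depth}.
\end{proof}

\begin{lemma}\label{lem:holder}
There are $c,C,\alpha>0$ with the following property. If $x\in V_1\cap\Omega$ and $\norm{v}\le c\sigma(x)$, then $x+v\in\Omega$ and
\[
\phi(x+v)-\phi(x)\le C\big(\norm{v}/\sigma(x)\big)^\alpha.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sigma}, translation by $v\neq0$ maps $B(x,R)$ into $\Omega$ for $R=C^{-1}\log(\sigma(x)/\norm{v})-C$, where $C$ is a suitable constant. If $c$ is small, then $R\ge1$ and Lemma~\ref{lem:schwarz} gives the estimate.
\end{proof}

\begin{lemma}\label{lem:step}
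There are $c_1,C>0$ such that for every $x\in V_1\cap\Omega$ there exists $x'\in D$ with $d_\Omega(x,x')\le C$, $\norm{x-x'}\le C\delta(x)$, and $\psi(x')\le\psi(x)-c_1/8$.
\end{lemma}

\begin{proof}
Let $t_1=c_1\sigma(x)$, where $c_1\in(0,1)$ is a small constant. For $\zeta\in\Cb$ with $\abs{\zeta}\le2t_1$, let $\ell(\zeta)$ be the $g$-length of the vector $a-x$ at the point $x+\zeta(a-x)$. Then
\[
\ell(\zeta)^2=\partial_\zeta\partial_{\bar\zeta}\,\phi\big(x+\zeta(a-x)\big).
\]
Jensen's formula on the disk of radius $2t$ and Lemma~\ref{lem:holder} give
\[
\int_{\abs{\zeta}\le t}\ell^2\,dA\le C(t/t_1)^\alpha\qquad(0<t\le t_1).
\]
Using the Cauchy-Schwarz inequality on dyadic annuli, we obtain
\[
\int_{-\pi}^{\pi}\int_0^{t_1}\ell(te^{i\theta})\,dt\,d\theta
=\int_{\abs{\zeta}\le t_1}\frac{\ell(\zeta)}{\abs{\zeta}}\,dA
\le C\sum_{k\ge0}2^{-k\alpha/2}\le C.
\]
So there is $\theta$ with $\abs{\theta}<r/\operatorname{diam}D$ for which the inner integral is at most $C$.

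Put $b=x+e^{i\theta}(a-x)\in\Bb(a;r)$, $z_t=x+t(b-x)\in D$, and $x'=z_{t_1}$. Then $d_\Omega(x,x')\le C$ and $\norm{x-x'}\le C\sigma(x)\le C\delta(x)$. If $c_1$ is small, then $\sigma(z_t)\le2\sigma(x)$ for $0\le t\le t_1$, and in particular $P(z_t)\ge8n$. Since $P_b\ge P/2$,
\[
\frac{d}{dt}\psi(z_t)=-\frac{P_b(z_t)-2n}{1-t}\le-\frac{P(z_t)}{4}\le-\frac1{8\sigma(x)}.
\]
Integrate from $0$ to $t_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Fix an integer $N\ge8(A_0+1)/c_1$. A step as in Lemma~\ref{lem:step} increases the Euclidean distance to $\xi$ by at most a bounded factor. So if $x$ is close enough to $\xi$, we can take $N$ successive steps without leaving $V_1$. The final point $x'$ satisfies $d_\Omega(x,x')\le C$ and $\norm{x-x'}\le C\delta(x)$. By~\eqref{eq:localization},
\[
\phi(x')\le\psi(x')\le\psi(x)-A_0-1\le\phi(x)-1.
\]
Since $\xi$ was arbitrary and $\partial\Omega$ is compact, the proposition follows.
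\end{proof}

\section{Proof of Theorem~\ref{thm:growth}}\label{sec:growth}

Assume that $(\Omega,d_\Omega)$ is Gromov hyperbolic. Let $d_o$ and $\lambda$ be as in~\eqref{eq:visual}, and let $K$ and $C_0$ be as in Proposition~\ref{prop:descent}. By Corollary~\ref{cor:heights} we can fix $\kappa\in(0,1]$ and $\gamma>0$ such that
\begin{equation}\label{eq:kappa}
\kappa\phi_0\le\frac\lambda4(1+h)\quad\text{and}\quad\delta\le Ce^{-\gamma h}.
\end{equation}
Hyperbolicity enters through the following estimate.

\begin{lemma}\label{lem:visual}
There is $C_1>0$ such that, if $\tau>0$ and $x,y,z\in\Omega$ with $h(x)\ge h(y)$, then
\[
\log\frac{d_o(z,y)+\tau}{d_o(x,y)+\tau}\le C_1\exp\Big(\lambda d_\Omega(x,z)-\frac\lambda2d_\Omega(x,y)\Big).
\]
\end{lemma}

\begin{proof}
By the triangle inequality for $d_o$, the left side is at most $d_o(x,z)/d_o(x,y)$. Further, $(x|z)_o\ge h(x)-d_\Omega(x,z)$ and $(x|y)_o\le h(x)-\frac12d_\Omega(x,y)$.
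\end{proof}

\begin{proposition}\label{prop:max}
There are $\beta,C>0$ such that for all $x,y\in\Omega$
\[
\norm{x-y}\le C\Big(d_o(x,y)\,e^{\kappa\phi_0(x)+\kappa\phi_0(y)}\Big)^\beta.
\]
\end{proposition}

\begin{proof}
First fix $M\ge1$ with $C_1e^{\lambda C_0-\lambda M/2}\le\kappa/2$, and put $C_2=C_1e^{\lambda(2M+4)}$. Then let
\[
0<\beta\le\min\{1,\ 1/C_2,\ \gamma/\lambda\}.
\]
One more smallness condition, depending only on $n$, $M$, and $C_2$, is imposed on $\beta$ in Case 1 below.

Let $f$ be one of the coordinate functions of $\Cb^n$. For $\tau>0$ define
\[
\Theta(x,y)=\log\abs{f(x)-f(y)}-\beta\Big(\log\big(d_o(x,y)+\tau\big)+\kappa\phi_0(x)+\kappa\phi_0(y)\Big).
\]
It suffices to bound $\Theta$ from above independently of $\tau$. By Corollary~\ref{cor:heights} the function $\phi_0$ is proper, so $\Theta$ attains its maximum at some point $(x,y)$, and there $f(x)\ne f(y)$. By symmetry we may assume $h(x)\ge h(y)$. Define
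\[
W(z)=\frac{\abs{f(z)-f(y)}}{\abs{f(x)-f(y)}}\,e^{-\beta\kappa(\phi(z)-\phi(x))}.
\]
Then $W(x)=1$ and $W(y)=0$. The inequality $\Theta(z,y)\le\Theta(x,y)$ and Lemma~\ref{lem:visual} give
\begin{equation}\label{eq:W}
\log W(z)\le\beta C_1\exp\Big(\lambda d_\Omega(x,z)-\frac\lambda2d_\Omega(x,y)\Big)\quad\text{for all }z\in\Omega.
\end{equation}

\medskip
\noindent\textbf{Case 1:} $d_\Omega(x,y)\le M$. By~\eqref{eq:W}, $\log W\le\beta C_2\le1$ on $B(x,2M+4)$. This ball contains $B(y,3)$. Since $W(y)=0$, Lemma~\ref{lem:section} provides $r_1=r_1(n)\in(0,1]$ such that $W\le1/2$ on $B(y,r_1)$. On $B(x,2M+4)$ consider the continuous function
\[
u=\min\{1,\ \beta C_2-\log W\}\ge0.
\]
Because $\log\abs{f-f(y)}$ is plurisubharmonic and $\Delta\phi=n$, we have $\Delta u\le n\beta$ weakly. Moreover $u(x)=\beta C_2$, and $u\ge\log2$ on $B(y,r_1)\subset B(x,M+1)$. Volume comparison and the weak Harnack inequality on $B(x,M+1)$ give
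\[
0<c(n,M)\le(n+C_2)\beta.
\]
We choose $\beta$ so small that this is false. Then Case 1 does not occur.

\medskip
\noindent\textbf{Case 2:} $d_\Omega(x,y)>M$. We claim that
\begin{equation}\label{eq:claim}
\abs{f(x)-f(y)}\le C\delta(x),
\end{equation}
where $C$ does not depend on $\tau$. This is clear if $x\in K$. Otherwise let $x'$ be given by Proposition~\ref{prop:descent}. By~\eqref{eq:W} and the choice of $M$, $\log W(x')\le\beta\kappa/2$. Since $\phi(x')\le\phi(x)-1$, it follows that
\[
\abs{f(x')-f(y)}\le e^{-\beta\kappa/2}\abs{f(x)-f(y)}.
\]
Hence
\[
(1-e^{-\beta\kappa/2})\abs{f(x)-f(y)}\le\abs{f(x)-f(x')}\le C_0\delta(x),
\]
which proves~\eqref{eq:claim}. Now $d_o(x,y)\ge ce^{-\lambda h(x)}$ and $\phi_0\ge0$. So~\eqref{eq:kappa} and~\eqref{eq:claim} give
\[
\Theta(x,y)\le C-\gamma h(x)+\beta\lambda h(x)\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
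Let $y\in B(x,2)$. Then $d_o(x,y)\le Ce^{-\lambda h(x)}$, and $\kappa\phi_0(x)+\kappa\phi_0(y)\le\lambda h(x)/2+C$ by~\eqref{eq:kappa}. So Proposition~\ref{prop:max} gives $\norm{x-y}\le Ce^{-\beta\lambda h(x)/2}$. By~\eqref{eq:cauchy}, every tangent vector $v$ at $x$ satisfies
\begin{equation}\label{eq:decay}
\norm{v}\le Ce^{-\beta\lambda h(x)/2}\abs{v}_g.
\end{equation}
Since $h\ge c\log(1/\delta)-C$, the theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:compactification}}\label{sec:compactification}

Put $s(x,y)=\norm{x-y}+\delta(x)+\delta(y)$. We will show that
\begin{equation}\label{eq:biholder}
s(x,y)\le Cd_o(x,y)^c\quad\text{and}\quad d_o(x,y)\le Cs(x,y)^c.
\end{equation}
These inequalities prove the theorem. Indeed, they show that $(x_j|x_k)_o\to\infty$ as $j,k\to\infty$ exactly when $(x_j)$ converges to a point of $\partial\Omega$, and that two such sequences are equivalent exactly when their limits agree. Passing to the limit in~\eqref{eq:biholder} gives continuity in both directions and the H\"older estimates.

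Along a unit speed geodesic from $x$ to $y$, the triangle inequality gives $h\ge(x|y)_o+\abs{t-t_*}$ at time $t$, where $t_*=h(x)-(x|y)_o$. Integrating~\eqref{eq:decay} gives $\norm{x-y}\le Ce^{-\beta\lambda(x|y)_o/2}$. By~\eqref{eq:kappa} we also have $\delta(x)+\delta(y)\le Ce^{-\gamma(x|y)_o}$. This proves the first inequality. For the second we need a lemma.

\begin{lemma}\label{lem:whitney}
If $\norm{x-y}\le\delta(x)/4$, then $d_o(x,y)\le C\delta(x)^c$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the disk of radius $\delta(x)/2$ centered at $x$ in a complex line through $x$ and $y$. Let $\ell(\zeta)$ be the $g$-length at $\zeta\in\mathcal D$ of a Euclidean unit vector tangent to $\mathcal D$. By Jensen's formula and~\eqref{eq:phi}, $\int_{\mathcal D}\ell^2\,dA\le C\Lambda(x)$. The eigenvalues of $g$ are bounded below and their product is $e^\phi$, so also $\ell\le C\delta(x)^{-n}$.

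Fix $p\in\mathcal D$. The Euclidean average, over $m\in\mathcal D$, of the $g$-length of the segment $[p,m]$ is at most
\[
C\int_{\mathcal D}\frac{\ell(\zeta)}{\norm{\zeta-p}}\,dA\le C\Lambda(x).
\]
Here we used the pointwise bound where $\norm{\zeta-p}\le\delta(x)^n$ and the Cauchy-Schwarz inequality elsewhere. So some path $[x,m]\cup[m,y]$ in $\mathcal D$ has $g$-length at most $C\Lambda(x)$. On $\mathcal D$ we have $h\ge c\Lambda(x)-C$. Cutting the path into pieces of length at most one and using~\eqref{eq:visual}, we get $d_o(x,y)\le C\Lambda(x)e^{-c\Lambda(x)}$.
\end{proof}

Since $d_o$ is bounded, we may assume that $s=s(x,y)$ is small. Then $x$ and $y$ lie in one of finitely many neighborhoods as in (L1). Let $t=As$, where the constant $A$ is so large that $\norm{x-y}\le\delta(x+t\nu)/4$. By Lemma~\ref{lem:whitney}, $d_o(x+t\nu,y+t\nu)\le Cs^c$.

Next move from $x$ to $x+t\nu$ by steps $z\mapsto z+\frac14\delta(z)\nu$, shortening the last step. By (L1), the values of $\delta$ at the starting points of these steps are comparable to a sequence which grows at least geometrically and is bounded by $Cs$. Summing the estimate of Lemma~\ref{lem:whitney} gives $d_o(x,x+t\nu)\le Cs^c$. The same holds for $y$, and the second inequality in~\eqref{eq:biholder} follows. \qed

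\part{Subelliptic estimates}

\section{Prior work and the proof of Theorem~\ref{thm:order}}\label{sec:order}

In this section $(\Omega,d_\Omega)$ need not be Gromov hyperbolic. We use two known results, stated here for a bounded pseudoconvex domain with Lipschitz boundary.

\begin{theorem}[Straube~\cite{St}]\label{thm:straube}
If statement (4) of Theorem~\ref{thm:order} holds for some $\epsilon\in(0,1/2)$, then $\Omega$ satisfies a subelliptic estimate of order $\epsilon$.
\end{theorem}

The smooth case is due to Catlin~\cite{Ca87}. Straube's statement is local, and the global form follows by a partition of unity as in~\cite[Section 15]{Z22}.

\begin{theorem}[{B\l ocki~\cite[Theorem 5.2]{Bl}}]\label{thm:blocki}
Let $\eta$ be as in Theorem~\ref{thm:harrington}, and let $G_x$ be the pluricomplex Green function of $\Omega$ with pole at $x$. If $\delta(x)$ is small, then
\[
\{G_x\le-1\}\subset\{\delta\le C\delta(x)\Lambda(x)^{n/\eta}\}.
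\]
\end{theorem}

On smoothly bounded domains, McNeal~\cite{Mc} derived lower bounds for the Bergman metric from subelliptic estimates. Khanh and Zampieri~\cite{KZ} extended this and also obtained bounded weights. On $\Cb$-convex domains, Sarkar~\cite{Sa} built weights from the logarithm of the Bergman kernel. What is added here is the treatment of arbitrary Lipschitz pseudoconvex domains and the link with the K\"ahler-Einstein metric.

We introduce a fifth statement:
\begin{enumerate}
\item[(5)] There is a smooth function $\Psi$ on $\Omega$ with $\abs{\Psi}\le C\Lambda$ and $i\partial\dbar\Psi\ge c\,\delta^{-2\epsilon}\,i\partial\dbar\norm{z}^2$.
\end{enumerate}
Taking $\Psi=\phi$ shows that (2) implies (5). Let $\mathsf K_\Omega$ be the Bergman kernel on the diagonal. Since $c\le\mathsf K_\Omega\le C\delta^{-2n}$, taking $\Psi=\log\mathsf K_\Omega$ shows that (3) implies (5). So Theorem~\ref{thm:order} follows from Theorem~\ref{thm:straube} and the next three lemmas.

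\begin{lemma}\label{lem:54}
If (5) holds for $\epsilon$, then (4) holds for every $\epsilon'\in(0,\epsilon)$.
\end{lemma}

\begin{proof}
We sum over dyadic scales, as in~\cite{St}. Take $V,\nu,t_0$ from (L1) and $k_0\ge1$ with $2^{-k_0}\le t_0$. Shrink $V$ so that $\delta\le2^{-k_0}$ on $V\cap\Omega$, and define
\[
G(z)=\sum_{k\ge k_0}k^{-3}\,\Psi(z+2^{-k}\nu).
\]
Each term is plurisubharmonic and bounded in absolute value by $Ck^{-2}$. So $G$ is bounded and continuous. A term with $2^{-k}\asymp\delta(z)$ gives $i\partial\dbar G\ge c\Lambda^{-3}\delta^{-2\epsilon}\,i\partial\dbar\norm{z}^2$ near $z$.
\end{proof}

\begin{lemma}
If (5) holds for $\epsilon$, then (2) holds for every $\epsilon'\in(0,\epsilon)$.
\end{lemma}

\begin{proof}
Let $E=\sum_jg^{j\bar j}=\Delta\norm{z}^2$. Then $\norm{v}^2\le E\abs{v}_g^2$, and $E\le C\delta^{2\epsilon}\Delta\Psi$ by (5). Applying~\eqref{eq:bochner} with $\mu=0$ to the coordinate functions gives $\Delta E\ge-CE$.

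Fix $x\in\Omega$ and write $B=B(x,1)$. By Corollary~\ref{cor:heights}, $\abs{\Psi}\le L:=C\Lambda(x)$ on $B(x,2)$. Let $\chi$ be a $2$-Lipschitz cutoff function which equals one on $B$ and is supported in $B(x,2)$. The Caccioppoli inequality for the nonnegative subharmonic function $\Psi+L$ gives $\int\chi^2\abs{\nabla\Psi}_g^2\le CL^2\vol B$. Hence
\[
\int_B\Delta\Psi\le\int\chi^2\Delta\Psi\le C\int\chi\abs{\nabla\chi}_g\abs{\nabla\Psi}_g\le CL\vol B.
\]
The weak Harnack inequality for $-\rho$ gives $\avg_B\delta^{\eta p}\le C\delta(x)^{\eta p}$. Choose $q\in(0,1/2]$ with $4\epsilon q\le\eta p$. The mean value inequality and H\"older's inequality now give
\[
E(x)^q\le C\big(\avg_B\delta^{4\epsilon q}\big)^{1/2}\big(\avg_B(\Delta\Psi)^{2q}\big)^{1/2}\le C\delta(x)^{2\epsilon q}L^q.
\]
Thus $E\le C\Lambda\delta^{2\epsilon}\le C\delta^{2\epsilon'}$.
\end{proof}

\begin{lemma}
If (1) holds for some $\epsilon<1/2$, then (3) holds for every $\epsilon'\in(0,\epsilon)$.
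\end{lemma}

\begin{proof}
All integrals in this proof are with respect to Lebesgue measure. Fix $\theta\in(\epsilon'/\epsilon,1)$. It is enough to consider points $x$ with $\delta(x)$ small. Put
\[
t=\delta(x)^\theta,\qquad r=\delta(x)^{\epsilon'},\qquad D_k=\Omega\cap\Bb(x;kr)\quad(k\ge1).
\]
We will localize the Bergman metric to one of the pseudoconvex open sets $D_k$.

\medskip
\noindent\textbf{Claim 1:} For every $\dbar$-closed $\omega\in L^2_{(0,1)}(\Omega)$ there is $w$ with $\dbar w=\omega$ and $\norm{w}_0\le C\norm{\delta^\epsilon\omega}_0$.

\medskip
\noindent\emph{Proof of Claim 1:} Since $\epsilon<1/2$ and $\partial\Omega$ is Lipschitz, the Hardy inequality $\norm{\delta^{-\epsilon}u}_0\le C\norm{u}_\epsilon$ holds, see~\cite[Section 1.4.4]{Gr}. Let $u\in\dom(\dbar^*)$ be a $(0,1)$-form and let $u_1$ be its projection onto $\ker\dbar$. Then $\dbar^*u_1=\dbar^*u$, so
\[
\abs{\langle\omega,u\rangle}=\abs{\langle\omega,u_1\rangle}\le C\norm{\delta^\epsilon\omega}_0\norm{u_1}_\epsilon\le C\norm{\delta^\epsilon\omega}_0\norm{\dbar^*u}_0.
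\]
The claim follows by duality. \hfill$\blacktriangleleft$

\medskip
\noindent\textbf{Claim 2:} Suppose $f$ is holomorphic on $D_k$ with $L^2$ norm one. Then there is a holomorphic function $\tilde f$ on $D_k$, with the same value and differential at $x$, such that $\norm{\tilde f}_{L^2(D_k)}\le C$ and $\norm{\delta^\epsilon\tilde f}_{L^2(D_k)}\le Ct^\epsilon$.

\medskip
\noindent\emph{Proof of Claim 2:} We use the argument of Chen~\cite{Ch} and Herbort~\cite{He} with an extra weight. Let $\chi$ be a smooth function which equals one on $(-\infty,-2]$ and zero on $[-1,\infty)$. Put
\[
\Phi=(2n+2)G_x+e^{G_x}+t^{-\eta}\rho,\qquad\omega=f\,\dbar(\chi\circ G_x).
\]
Then $\Phi$ is plurisubharmonic and $i\bar\omega\wedge\omega\le H\,i\partial\dbar\Phi$, where $H=\abs{f}^2\chi'(G_x)^2e^{-G_x}$. H\"ormander's estimate, in the form for non-smooth weights given in~\cite{Bl}, provides $w$ on $D_k$ with $\dbar w=\omega$ and $\int\abs{w}^2e^{-\Phi}\le\int He^{-\Phi}$.

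By Theorem~\ref{thm:blocki}, $\delta\le t$ on $\{G_x\le-1\}$, so $t^{-\eta}\rho\ge-C$ there. Hence $\int He^{-\Phi}\le C$. The function $w$ is holomorphic near $x$, and the pole of $\Phi$ forces $w(x)=0$ and $dw_x=0$. So $\tilde f=\chi(G_x)f-w$ is holomorphic, has the required value and differential, and satisfies
\[
\int_{D_k}\abs{\tilde f}^2e^{-t^{-\eta}\rho}\le C.
\]
Finally, $1+(\delta/t)^{2\epsilon}\le Ce^{-t^{-\eta}\rho}$ because $-\rho\ge c\delta^\eta$. \hfill$\blacktriangleleft$

\medskip
Fix a non-zero $v\in\Cb^n$. For $a\in\Cb$ and a bounded open set $D\ni x$, let $N_a(D)$ be the norm of the functional $\mathcal Lf=af(x)+df_x(v)$ on the Bergman space of $D$.

\medskip
\noindent\textbf{Claim 3:} There are $k$ and $C$, independent of $x$, $v$, and $a$, such that $N_a(D_k)\le CN_a(\Omega)$.

\medskip
\noindent\emph{Proof of Claim 3:} Let $f$ be holomorphic on $D_{j+1}$ with norm one, and let $\tilde f$ be given by Claim 2. Choose $\chi\in C_c^\infty(\Bb(x;(j+1)r))$ with $0\le\chi\le1$, $\chi=1$ on $\Bb(x;jr)$, and $\norm{d\chi}\le C/r$. By Claim 1 there is $w$ on $\Omega$ with $\dbar w=\tilde f\,\dbar\chi$ and $\norm{w}_0\le Ct^\epsilon/r$. Now $\chi\tilde f-w$ is holomorphic on $\Omega$, $w$ is holomorphic on $D_j$, and $\mathcal Lf=\mathcal L(\chi\tilde f-w)+\mathcal Lw$. Therefore
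\[
N_a(D_{j+1})\le CN_a(\Omega)+C\delta(x)^{\theta\epsilon-\epsilon'}N_a(D_j).
\]
The Cauchy estimates on $\Bb(x;\delta(x))\subset D_1$ give $N_a(D_1)\le C\delta(x)^{-n-1}(\abs{a}+\norm{v})$. Testing on affine functions gives $\abs{a}+\norm{v}\le CN_a(\Omega)$. So any $k$ with $(k-1)(\theta\epsilon-\epsilon')\ge n+1$ works. \hfill$\blacktriangleleft$

\medskip
Let $f$ be holomorphic on $D_k$ with norm one and $\abs{f(x)}^2=\mathsf K_{D_k}(x)\ge\mathsf K_\Omega(x)$. Testing $\mathcal L$ on $\langle z-x,v\rangle f(z)$ gives
\[
N_a(D_k)\ge\frac{\norm{v}}{kr}\,\mathsf K_\Omega(x)^{1/2}\quad\text{for every }a\in\Cb.
\]
The length of $v$ in the Bergman metric of $\Omega$ at $x$ is $\mathsf K_\Omega(x)^{-1/2}\min_aN_a(\Omega)$. By Claim 3 it is at least $c\norm{v}/r=c\,\delta(x)^{-\epsilon'}\norm{v}$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:intersection}}\label{sec:final}

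Theorem~\ref{thm:main} is the case $m=1$ of the corollary. Let $\Omega=\bigcap_j\Omega_j$. This domain is pseudoconvex and $\delta_\Omega=\min_j\delta_{\Omega_j}$. By Theorem~\ref{thm:growth} and~\eqref{eq:phi}, the function $\Psi=\sum_j\phi_{\Omega_j}$ satisfies statement (5) on $\Omega$ for some $\epsilon\in(0,1/2)$. Lemma~\ref{lem:54} and Theorem~\ref{thm:straube} then give a subelliptic estimate of every order less than $\epsilon$. \qed

\part{An example}

\section{The Lipschitz hypothesis is sharp}\label{sec:example}

In this section we construct Example~\ref{ex:holder}. Let $\mathcal D=\{w\in\Cb:\abs{w-1}<1\}$ and $H(w)=1/\log(4/w)$, using the principal branch. Write $w=t+is=re^{i\theta}$ and define
\[
Q(w)=(2\cos\theta-r)e^{\re H(w)},\qquad
\Omega=\{(w,z)\in\mathcal D\times\Cb^{n-1}:\norm{z}^2<Q(w)\}.
\]
This domain is bounded. Since $r(2\cos\theta-r)=1-\abs{w-1}^2$, the map
\[
(w,z)\mapsto\big(w-1,\ w^{1/2}e^{-H(w)/2}z\big)
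\]
is a biholomorphism from $\Omega$ onto the unit ball. It extends biholomorphically across the boundary points with $w\ne0$, so $\partial\Omega$ is smooth there. The remaining boundary points have $w=0$ and $\norm{z}^2\le2$.

\subsection{Boundary regularity}
We have $H'(w)=1/(w\log^2(4/w))$ and
\[
e^{-\re H}\,\partial_tQ=\frac{2\sin^2\theta}{r}-\cos\theta+(2\cos\theta-r)\re H'(w).
\]
Let $r$ be small. If $\pi/4\le\abs{\theta}\le\pi/2$, the first term is at least $1/r$ and dominates the others. If $\abs{\theta}\le\pi/4$, then $\arg H'=-\theta+o(1)$, so the last term is at least $c/(r\log^2r)$. Thus, for $t\ge0$ and small $r>0$,
\begin{equation}\label{eq:Q}
\partial_tQ\ge\frac{c}{r\log^2r}\quad\text{and}\quad\abs{\partial_sQ}\le\frac Cr,
\end{equation}
the second bound being immediate.

Fix a small $t_0>0$. Then $Q(t_0)>2$, so there are $A>2$ and a small $s_0>0$ such that $Q(t_0+is)>A$ for $\abs{s}<s_0$. Since $Q$ increases in $t$, within $\{\abs{t}<t_0,\ \abs{s}<s_0,\ \norm{z}^2<A\}$ the domain $\Omega$ is the set $\{t>T(s,\norm{z}^2)\}$, where
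\[
T(s,y)=\inf\{t>0:Q(t+is)>y\}\qquad(0\le y<A).
\]
The function $T$ is continuous, because $Q$ is continuous and strictly increasing in $t$ for $0<t\le t_0$. When $s\ne0$ we have $Q(is)<0$, so $Q(T+is)=y$. Implicit differentiation and~\eqref{eq:Q} then give
\[
\abs{\partial_yT}\le C\quad\text{and}\quad\abs{\partial_sT}\le C\log^2\abs{s}.
\]
Hence $T$ is of class $C^{0,\alpha}$ for every $\alpha<1$.

\subsection{Failure of subellipticity}
We use the classical argument that an analytic disk in the boundary obstructs compactness, compare~\cite{FS}. For small $r_0$, the domain $\Omega$ contains the product $S\times\{\norm{z}<1\}$, where $S=\{\abs{\theta}<\pi/4,\ 0<r<r_0\}$. The functions $f_k(w)=k^{-1}(w+1/k)^{-2}$ are bounded in $L^2(\mathcal D)$, converge pointwise to zero, and have $L^2(S)$ norms bounded below. So no subsequence converges in $L^2(S)$.

The forms $f_k(w)\,d\bar z_1$ are $\dbar$-closed and bounded in $L^2_{(0,1)}(\Omega)$. Let $u_k$ be the canonical solution of $\dbar u_k=f_k\,d\bar z_1$. Then $u_k-\bar z_1f_k$ is holomorphic. On $S\times\{\norm{z}<1\}$, the function $\bar z_1(f_k-f_l)$ is orthogonal to all square integrable holomorphic functions. Hence
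\[
\norm{u_k-u_l}_0\ge c\norm{f_k-f_l}_{L^2(S)},
\]
and the canonical solution operator is not compact. A subelliptic estimate would make it compact, since the inclusion $W^\epsilon(\Omega)\subset L^2(\Omega)$ is compact. So $\Omega$ satisfies no subelliptic estimate. \qed

\end{document}
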